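# Every Alternation Helps Monotone Computation

Claude

*Autonomous unpublished manuscript*

**Abstract.** By the Immerman–Szelepcsényi theorem, the logspace alternation hierarchy and the logspace oracle hierarchy both collapse to NL. Grigni and Sipser (1992) showed that the first step of this collapse fails for monotone computation. Håstad and Goldmann (1991) showed that monotone threshold circuits gain power with each layer, but their bound degrades with the depth and vanishes at logarithmic depth. Does every further alternation help?

We prove that it does. Both monotone logspace hierarchies are infinite, and the gap between $\Sigma_k$ and $\Pi_k$ can be as large as $s$ versus $s^{\Omega(\log s)}$, which is optimal for fixed $k$. Moreover, there is an absolute constant $\varepsilon>0$ such that, for every $2\le d\le s^\varepsilon$, some monotone AND/OR circuit of size $s$ and depth $d$ has no equivalent monotone threshold circuit of depth $d-1$ with $2^{s^\varepsilon}$ gates. The proofs use a lifting argument in which both players hold keys and each is charged only for his or her own messages.

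## 1 Introduction

A computation that alternates between existential and universal choices can sometimes be rearranged to alternate less. The best-known example is inductive counting [13, 22], which removes any constant number of alternations from a logspace machine. That construction must certify that certain edges of a graph are absent, so it needs negations.

In this work we study computation without negations, in the framework of Grigni and Sipser [10]. Throughout, the *inputs* of a circuit are its variables and the constants $0$ and $1$. A *node* is a gate or an input, and the *children* of a gate are the nodes it reads. Logarithms are binary.

### 1.1 Monotone Circuits and Depth

**Definition 1.1 (Monotone Threshold Circuit).** A *monotone threshold gate* with children $h_1,\dots,h_t$ outputs $1$ iff $\sum_i w_ih_i\ge\theta$. Here $\theta$ and the weights $w_i\ge0$ are arbitrary reals. A *monotone threshold circuit* consists of such gates. Its *depth* is the largest number of gates on a path.

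Special cases include AND, OR, and majority gates of unbounded fan-in. Klawe, Paul, Pippenger, and Yannakakis [16] separated depth $d$ from depth $d-1$ for monotone AND/OR circuits. Following Yao [24], Håstad and Goldmann [12] did so for monotone threshold circuits. The hard functions are read-once formulas, and for formulas of size $s$ the lower bounds have the form $\exp(s^{\Theta(1/d)})$. They are trivial once $d$ reaches $\log s$.

### 1.2 Monotone Logspace Hierarchies

A *$k$-stratified circuit* is a circuit of fan-in-two AND and OR gates whose gates are partitioned into possibly empty *strata* $1,\dots,k$. Each child of a gate in stratum $j$ is an input or lies in a stratum $j'\ge j$. The strata are alternately *existential* and *universal*. The circuit has type $\Sigma_k$ if stratum $1$ is existential, and type $\Pi_k$ otherwise.

**Definition 1.2 (Alternating Programs and Oracle Circuits).** Call a gate *restricted* if it is an AND gate in an existential stratum or an OR gate in a universal stratum. A stratified circuit is

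1. an *alternating program* if every restricted gate has a child that is an input, and
2. an *oracle circuit* if every restricted gate has a child outside its own stratum.

An existential stratum is a nondeterministic branching program. In an alternating program its edges are labeled by inputs. In an oracle circuit they may also be labeled by the results of deeper strata.

Polynomial size and constant $k$ thus give the monotone versions of the two logspace hierarchies studied by Ruzzo, Simon, and Tompa [21]. In both, $\Sigma_1$ is mNL and $\Pi_1$ is its dual co-mNL. Grigni and Sipser [10] proved that these two classes differ. This does not exclude a collapse to a higher level, and to our knowledge the higher levels have not been separated.

For both depth and space, we therefore ask:

> *Does each additional alternation increase the power of monotone computation, however many alternations are already available?*

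### 1.3 Our Contribution

We answer the question affirmatively in all three models. In the following theorems, $\varepsilon>0$ is an absolute constant and $s$ is any sufficiently large integer. The hard functions are explicit and have at most $s$ variables. The lower bounds hold for non-uniform circuits.

**Theorem 1.3.** *For every $2\le d\le s^\varepsilon$, there is a function computed by a monotone AND/OR circuit of depth $d$ with at most $s$ wires, for which every monotone threshold circuit of depth at most $d-1$ has more than $2^{s^\varepsilon}$ gates.*

**Theorem 1.4.** *For every $1\le k\le s^\varepsilon$, there is a function computed by a $\Sigma_k$ oracle circuit with at most $s$ gates, for which every $\Pi_k$ oracle circuit has more than $s^{\varepsilon\log s}$ gates.*

**Theorem 1.5.** *For every $3\le k\le s^\varepsilon$, there is a function computed by a $\Sigma_k$ alternating program with at most $s$ gates, for which every $\Pi_k$ alternating program has more than $s^{\varepsilon\log s}$ gates.*

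The exponent in Theorem 1.3 does not depend on $d$, so the theorem improves on [12, 16] already for large constant depth. For fixed $k$, Theorems 1.4 and 1.5 are optimal up to the value of $\varepsilon$ (see Section 4).

**Corollary 1.6.** *In both monotone logspace hierarchies, $\Sigma_k$ and $\Pi_k$ are incomparable for every $k\ge1$. In particular, both hierarchies are infinite.*

Let $\mathrm{mNC}^i$ and $\mathrm{mTC}^i$ be the classes defined by polynomial-size monotone circuits of depth $O(\log^i\nu)$ on $\nu$ variables, with fan-in-two gates and majority gates, respectively.

**Corollary 1.7.** *For every $i\ge0$, $\mathrm{mTC}^i\subsetneq\mathrm{mNC}^{i+1}$.*

The case $i=0$ is due to Yao [24].

All three proofs hide a path in a graph behind table lookups. For each vertex, one player holds a key and the other holds the table. The roles change along the path, and this forces the alternations. The difficulty is that each player now holds both keys and tables, so restricting the tables could reveal keys. We avoid this by keeping a separate set of tables for every possible key vector.

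*Organization of this article.* Section 2 reviews earlier work. Section 3 develops the lifting argument and proves Theorem 1.3. Sections 4 and 5 apply it to the oracle hierarchy and the alternation hierarchy.

## 2 Related Work

*Monotone depth hierarchies.* Karchmer and Wigderson [15] characterized monotone depth by a communication game. Nisan and Wigderson [17] related the theorem of [16] to the number of rounds needed for pointer jumping. Raz and McKenzie [19] separated the levels of monotone NC.

The closest result at large depth is by de Rezende, Nordström, and Vinyals [5]. They proved a round-aware lifting theorem and used it to separate consecutive levels of monotone AC exponentially. Their separation concerns AND/OR gates and depths that differ by a logarithmic factor. The supercritical trade-offs of [4, 8] also compare widely separated depths. Chen, Oliveira, and Servedio [3] separate weighted from unweighted monotone threshold gates at small depth. We know of no earlier separation of depth $d$ from depth $d-1$ for superlogarithmic $d$.

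*Monotone space.* Besides $\mathrm{mNL}\ne\text{co-mNL}$ [10], the closest result is by Johannsen [14]. He extended the method of [19] to semi-unbounded circuits and showed that $\mathrm{mNC}^i\subsetneq\mathrm{mSAC}^i\subsetneq\mathrm{mAC}^i$. These arguments exploit the fact that one fixed player sends few bits. In our setting, each player may be talkative in some phases and quiet in others.

*Techniques.* Lifting with the index gadget is due to [19]. Obtaining a monotone function from a rectangle cover goes back to Razborov [20]. Blockwise density and its restoration come from [7, 9]. Lemma 3.8 is a variant of the uniformity lemma of Göös, Pitassi, and Watson [9], proved by hypercontractivity in the manner of [6]. Discarding dangerous inputs before each message follows Chattopadhyay et al. [2]. Selecting a child of a threshold gate by averaging follows [11, 12].

We add the use of keys on both sides, the bookkeeping by separate table sets, and a simulation step that passes a weighted threshold gate with queries to only one player.

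## 3 Extending Lifting to Two Key Holders

We fix the parameters once. Let $n$ be the largest power of $16$ with $n^{82}\le s$, and put
$$m=n^{26},\qquad N=n^{1/4},\qquad \varepsilon=10^{-5}.$$
For large $s$ we have $\log n\ge(\log s)/83$, and hence
$$s^\varepsilon\le N^{1/10}\qquad\text{and}\qquad s^{\varepsilon\log s}\le 2^{(\log^2 n)/6}.\tag{1}$$
All circuits that we construct have $O(n^3m^3)\le s$ wires.

### 3.1 The Classic Lifting Framework

Consider a directed path with $N$ vertices. Each vertex either points to its successor or is idle, and the last vertex is always idle. Then either the first vertex is idle, or some vertex points to an idle vertex. Finding such a place takes about $\log N$ queries.

In the classic framework, Alice holds a key in $[m]=\{1,\dots,m\}$ for each vertex. Bob holds a table that assigns a status to each vertex and each possible key. Unless Alice sends $\Omega(\log N\log m)$ bits, or Bob sends very many, the players cannot find the place. This separates mNL from co-mNL.

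The example goes no further, since the corresponding function is reachability in a layered graph and lies in mNL. For higher levels we need stretches that are hard when Bob is quiet, so Bob must hold keys as well.

This causes a problem. A standard simulation shrinks the table holder's set of inputs whenever it answers a query. The many queries triggered by a talkative player would shrink the quiet player's set far more than the quiet player's own messages do. We would lose control of the quiet player's keys.

### 3.2 The Hard Functions

Write $A$ and $B$ for Alice and Bob, and $\bar R$ for the opponent of player $R$.

**Definition 3.1 (Arena).** An *arena* is a directed acyclic graph on $V=\mathbb F_2^{\log n}$ with a *root* and a partition $V=V_A\cup V_B$. Player $R$ *owns* the vertices in $V_R$. The set of out-neighbors of $v$ is $\Gamma(v)$. The *data* of $R$ consist of a key vector $x\in[m]^{V_R}$ and a table $y\colon V_{\bar R}\times[m]\to V$.

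Smaller graphs are padded with isolated vertices. For each vertex $v$, its owner holds $x_v$ and the other player holds $y(v,\cdot)$.

An *entry* of a vertex $w$ is a pair $(v,p)$ with $w\in\Gamma(v)$ and $p\in[m]$. The root has the additional entry $*$.

**Definition 3.2 (Function of an Arena).** There is a variable $e_{\kappa,w,q}$ for each vertex $w$, entry $\kappa$ of $w$, and $q\in[m]$. Define
$$g_{\kappa,w}=\begin{cases}\displaystyle\bigvee_{q\in[m]}\Big(e_{\kappa,w,q}\wedge\bigwedge_{u\in\Gamma(w)}g_{(w,q),u}\Big)&\text{if }w\in V_A,\\[2mm] \displaystyle\bigwedge_{q\in[m]}\Big(e_{\kappa,w,q}\vee\bigvee_{u\in\Gamma(w)}g_{(w,q),u}\Big)&\text{if }w\in V_B.\end{cases}\tag{2}$$
The function of the arena is $F=g_{*,\mathrm{root}}$.

With the variable $e_{(v,p),w,q}$ we associate four conditions:
$$x_v=p,\qquad y(v,p)=w,\qquad x_w=q,\qquad y(w,q)\notin\Gamma(w).\tag{3}$$
The first two are the *entry conditions*, and they are omitted for the entry $*$. Each condition concerns the data of one player.

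Alice's data determine an assignment $a$ that sets a variable to $1$ iff all of her conditions hold. Bob's data determine an assignment $b$ that sets a variable to $0$ iff all of his conditions hold.

**Observation 3.3.** *For all data, $F(a)=1$ and $F(b)=0$.*

*Proof.* We show by induction from the sinks that $g_{\kappa,w}(a)=1$ whenever Alice's entry condition, if there is one, holds.

If $w\in V_A$, take $q=x_w$. Then $e_{\kappa,w,q}=1$, and her entry condition holds for every $g_{(w,q),u}$.

If $w\in V_B$, consider any $q$ and put $u=y(w,q)$. If $u\notin\Gamma(w)$, then $e_{\kappa,w,q}=1$. Otherwise her entry condition holds for $g_{(w,q),u}$.

The argument for Bob is dual. ∎

### 3.3 Proving the Main Result

We descend through a supposed circuit for $F$ while restricting the players' data.

**Definition 3.4 (State).** A *state* consists of

1. a set $Q$ of *queried* vertices, with a key $\xi_v\in[m]$ and an *answer* $\rho(v)\in V$ for each $v\in Q$,
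2. a nonempty set $P_R$ of key vectors for each player $R$, and
3. a nonempty set $T_R(x)$ of tables for each $x\in P_R$.

The data of $R$ in this state are the pairs $(x,y)$ with $x\in P_R$ and $y\in T_R(x)$. They must satisfy $x_v=\xi_v$ for $v\in Q\cap V_R$ and $y(v,\xi_v)=\rho(v)$ for $v\in Q\cap V_{\bar R}$.

In the *initial state*, $Q$ is empty and all data are present. A node $h$ *separates* a state if $h(a)=1$ and $h(b)=0$ for all data in the state.

A set of key vectors of $R$ is *$\delta$-dense* if a uniformly random member $x$ satisfies
$$\Pr[x_I=\gamma]\le n^{-\delta|I|}\qquad\text{for all }I\subseteq V_R\setminus Q\text{ and }\gamma\in[m]^I.$$
Shrinking a $\delta$-dense set by a factor of at most $n$ leaves it $(\delta-1)$-dense. A state is *regular* if both key sets are $14$-dense and each table set contains at least a $2^{-n^2}$ fraction of all tables.

**Definition 3.5 (Move).** A *move of $R$ of cost $c$* first names a possibly empty set $I\subseteq V_R\setminus Q$. We then choose arbitrary answers on $I$. The move adds $I$ to $Q$ and passes to a state with subsets of the old data, such that

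- $P_R$ shrinks by a factor of at most $2^cn^{24|I|}$,
- $P_{\bar R}$ shrinks by a factor of at most $2^c$, and
- the table set of each remaining key vector shrinks by a factor of at most $2^cn^{|I|}$.

#### The central step

The following theorem supplies the two kinds of moves that we need.

**Theorem 3.6.** *Consider a regular state.*

*(a) Message move. Let $\delta\in\{16,24\}$, and let $\mu$ be a function of the data of $R$ with at most $2^\ell$ values. There is a move of $R$ of cost $\ell+1$ that makes $\mu$ constant, with a value that is known before the answers are chosen. The set $P_R$ becomes $\delta$-dense and shrinks by a factor of at most $2^{\ell+1}n^{\delta|I|}$. The set $P_{\bar R}$ loses at most an $n^{-2}$ fraction of its members.*

*(b) Gate move. Let $S\ge n$. Suppose that both key sets are $23$-dense and that a monotone threshold gate with at most $S$ children separates the state. For some player $R$, there is a move of $R$ of cost $4\log S+2$ after which a child of the gate separates the state. The set $P_R$ becomes $16$-dense, and $P_{\bar R}$ shrinks by a factor of at most $12$.*

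The last sentence of (a) resolves the problem from Section 3.1: the opponent's key set barely changes, however large $I$ is. The proof needs two tools.

#### Restoring density

**Lemma 3.7.** *Let $P$ be a nonempty set of key vectors of $R$, and let $\delta>0$. There are $I\subseteq V_R\setminus Q$ and $\gamma\in[m]^I$ such that $\{x\in P:x_I=\gamma\}$ has at least $n^{-\delta|I|}|P|$ members and is $\delta$-dense once $I$ is added to $Q$.*

*Proof.* Choose an inclusion-maximal $I$ for which some $\gamma$ satisfies the size bound; the empty set satisfies it. If density failed on a nonempty set $J$, then $I\cup J$ would satisfy the size bound as well. ∎

#### Uniformity of lookups

A key vector $x$ of $R$ *fits* a set $T$ of tables of $\bar R$ if
$$\Pr_{y\in T}\big[y(v,x_v)=\zeta_v\text{ for all }v\in I\big]\ge\tfrac12n^{-|I|}$$
for all $I\subseteq V_R\setminus Q$ and $\zeta\in V^I$. It is *safe* if it fits $T_{\bar R}(x')$ for all but an $n^{-2}$ fraction of the $x'\in P_{\bar R}$.

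**Lemma 3.8.** *In a regular state, at least half of each player's key vectors are safe.*

*Proof.* We use the hypercontractive inequality [1], [18, Ch. 9]: for $\varphi\colon\{0,1\}^M\to\mathbb R$ and $0\le\tau\le1$,
$$\sum_{W\subseteq[M]}\tau^{|W|}\hat\varphi(W)^2\le\big(\mathbb E|\varphi|^{1+\tau}\big)^{2/(1+\tau)}.$$
Suppose that $0\le\varphi\le2^{n^2}$ and $\mathbb E\varphi=1$. Taking $\tau=n^{-2}$ gives $\mathbb E\varphi^{1+\tau}\le2$, and so
$$\sum_{|W|=t}\hat\varphi(W)^2\le4n^{2t}.\tag{4}$$

Fix $T=T_{\bar R}(x')$. For nonempty $I\subseteq V_R\setminus Q$ and $\lambda\in(V\setminus\{0\})^I$, let
$$\Delta_{I,\lambda}(x)=\mathbb E_{y\in T}\,(-1)^{\sum_{v\in I}\langle\lambda_v,\,y(v,x_v)\rangle}.$$
The bits $\langle\lambda_v,y(v,p)\rangle$, for $(v,p)\in I\times[m]$, are independent and uniform when $y$ is a uniform table. For uniform $y\in T$, their joint distribution therefore has a density $\varphi\le2^{n^2}$ with respect to the uniform distribution.

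We have $\Delta_{I,\lambda}(x)=\hat\varphi(\{(v,x_v):v\in I\})$, and different values of $x_I$ give different sets of size $|I|$. By (4) and $14$-density,
$$\mathbb E_{x\in P_R}|\Delta_{I,\lambda}(x)|\le\big(n^{-14|I|}\cdot4n^{2|I|}\big)^{1/2}=2n^{-6|I|}.$$
There are at most $n^{2t}$ pairs $(I,\lambda)$ with $|I|=t$. Hence $\sum_{I,\lambda}|\Delta_{I,\lambda}(x)|$ has expectation at most $4n^{-4}$, and it exceeds $1/2$ with probability at most $8n^{-4}$. Whenever it is at most $1/2$, Fourier inversion on $V^I$ shows that $x$ fits $T$.

Average over $x'$ and apply Markov's inequality. The fraction of unsafe $x$ is at most $8n^{-2}\le1/2$. ∎

#### Proving the central step

*Proof of Theorem 3.6(a).* For each safe $x\in P_R$, choose a most frequent value of $\mu(x,\cdot)$ on $T_R(x)$ and keep only the tables that give this value. Then keep only the safe key vectors whose chosen value is the most common one. The table sets shrink by a factor of at most $2^\ell$. By Lemma 3.8, the key set shrinks by a factor of at most $2^{\ell+1}$.

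Apply Lemma 3.7 with parameter $\delta$, restrict to $x_I=\gamma$, and name $I$. Let $\zeta$ be the answers.

Pick any remaining key vector $x$ of $R$. Delete the $x'\in P_{\bar R}$ for which $x$ does not fit $T_{\bar R}(x')$. Since $x$ is safe, these form at most an $n^{-2}$ fraction. For all other $x'$, keep the tables with $y(v,\gamma_v)=\zeta_v$ for all $v\in I$. Since $x_I=\gamma$, these table sets shrink by a factor of at most $2n^{|I|}$. ∎

*Proof of Theorem 3.6(b).* Delete the unsafe key vectors of both players simultaneously. Both key sets remain $22$-dense. Each remaining key vector fits the table sets of all but a $2n^{-2}$ fraction of the opponent's remaining key vectors. Sample each player's data by choosing a uniform key vector and then a uniform table from its table set.

*Choosing the child.* For each child $h_i$, let $\alpha_i=\Pr[h_i(a)=1]$ and $\beta_i=\Pr[h_i(b)=0]$. Let $E_A$ be the event that $h_i(a)=1$ for some $i$ with $\alpha_i<S^{-4}$. Let $E_B$ be the event that $h_i(b)=0$ for some $i$ with $\beta_i<S^{-4}$. Each has probability at most $S^{-3}$.

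Let $\alpha_i'$ and $\beta_i'$ be the corresponding probabilities conditioned on the complements of $E_A$ and $E_B$. Since the gate separates the state,
$$\sum_iw_i\alpha_i'\ge\theta>\sum_iw_i(1-\beta_i').$$
The weights are nonnegative, so $\alpha_i'+\beta_i'>1$ for some $i$. Fix this child and drop the index. Both $\alpha'$ and $\beta'$ are positive, which implies $\alpha,\beta\ge S^{-4}$. Also,
$$\alpha+\beta>1-2S^{-3}.\tag{5}$$
By symmetry we may assume that $\alpha\le\beta$. Then $\beta\ge1/3$, and the move will be Alice's.

*Restricting Alice.* Keep the key vectors for which at least an $\alpha/2$ fraction of the tables give $h(a)=1$, and keep only those tables. At least an $\alpha/2$ fraction of the key vectors remain. Apply Lemma 3.7 with $\delta=16$, restrict to $x_I=\gamma$, and name $I$.

*Restricting Bob.* If $I$ is empty, keep the key vectors for which at least a $\beta/2$ fraction of the tables give $h(b)=0$, and keep only those tables. This shrinks his key set and his table sets by factors of at most $6$.

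Now let $I$ be nonempty, with answers $\zeta$. Alice's key set was $22$-dense, so $(\alpha/2)n^{-16|I|}\le n^{-22|I|}$. That is, $\alpha\le2n^{-6|I|}$. Together with (5) and $S^{-4}\le\alpha$, this gives
$$1-\beta<\alpha+2S^{-3}\le3\alpha^{3/4}\le n^{-4|I|}.$$
By Markov's inequality, for all but an $n^{-2}$ fraction of Bob's key vectors $x'$, the fraction of $T_B(x')$ with $h(b)=1$ is at most $n^{2-4|I|}\le\frac14n^{-|I|}$.

Fix a remaining key vector $x$ of Alice. Keep those $x'$ that have the property just stated and for which $x$ fits $T_B(x')$. This deletes at most a $3n^{-2}$ fraction. For each remaining $x'$, at least a $\frac14n^{-|I|}$ fraction of the tables both produce the answers $\zeta$ and give $h(b)=0$. Keep these tables.

In both cases $h$ separates the new state. In total, $P_A$ has shrunk by a factor of at most $4S^4n^{16|I|}$ and $P_B$ by a factor of at most $12$. Each remaining table set has shrunk by a factor of at most $2S^4n^{|I|}$. ∎

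#### Sequences of moves

**Lemma 3.9.** *Consider moves from Theorem 3.6 that start in the initial state and have total cost at most $\sqrt N$. Whatever the answers are, $|Q|\le\sqrt N$ and every table set contains at least a $2^{-n^2}$ fraction of all tables.*

*If all moves are message moves, then every state is regular, and the moves of $\bar R$ together shrink $P_R$ by a factor of at most $2$.*

*Proof.* Let $q=|Q\cap V_R|$. Then
$$m^{|V_R|}\,2^{-\sqrt N}n^{-24q}\le|P_R|\le m^{|V_R|-q}.$$
As $m=n^{26}$, we get $n^{2q}\le2^{\sqrt N}$. Summing over both players gives $|Q|\le\sqrt N$. Each table set therefore contains at least a $(2n)^{-\sqrt N}\ge2^{-n^2}$ fraction of all tables.

For the second claim, there are at most $\sqrt N$ moves, and $(1-n^{-2})^{\sqrt N}\ge1/2$. The set $P_R$ is $16$-dense initially and after every move of $R$. Hence it is always $15$-dense. ∎

The bound on $|Q|$ holds for all answers. We may therefore apply it to $Q\cup I$ before choosing the answers on $I$.

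A directed path from the root *explains* the answers if

- its last vertex is unqueried,
- every queried vertex on the path has its successor on the path as its answer, and
- every queried vertex $v$ off the path has the *idle* answer $\rho(v)=v$.

To *answer along* a path is to choose answers by the last two rules.

**Lemma 3.10.** *If a path explains the answers of a regular state, then no input separates that state.*

*Proof.* Constants do not separate. Suppose that $e_{\kappa,w,q}$ does. Then its conditions (3) hold for all data in the state. By density, the key of an unqueried vertex is not constant. So $w$ is queried and $\rho(w)\notin\Gamma(w)$.

If $\kappa=*$, then $w$ is the root. If $\kappa=(v,p)$, then $v$ is queried for the same reason, and $\rho(v)=w\ne v$. In both cases $w$ lies on the path. Being queried, it is not the last vertex. Hence $\rho(w)\in\Gamma(w)$, a contradiction. ∎

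#### The depth hierarchy

*Proof of Theorem 1.3.* The arena has layers $L_1,\dots,L_d$. Layer $L_1$ consists of the root, and each other layer has $N$ vertices. All edges from $L_j$ to $L_{j+1}$ are present. The owner $R_j$ of $L_j$ is Alice for odd $j$ and Bob for even $j$.

*Upper bound.* In (2), the inner operation for layer $j$ is the same as the outer operation for layer $j+1$. Merge these two operations. For layer $d$, the inner expression is a single variable. The resulting circuit has depth $d$.

*Lower bound.* Suppose that $F$ has a monotone threshold circuit of depth at most $d-1$ with at most $2^{s^\varepsilon}$ gates. By (1), it has at most $S=2^{N^{1/5}}$ nodes. By Observation 3.3, its output separates the initial state.

To *refresh* a player is to make a message move of that player with $\ell=0$ and $\delta=24$. As long as the current separating node is a gate, perform another round. Round $j$ has three steps:

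1. Refresh $\bar R_j$.
2. Make a gate move, and pass to the separating child.
3. Refresh the player who made the gate move.

There are at most $d-1$ rounds. Their total cost is at most $d(4\log S+4)\le\sqrt N$, so Lemma 3.9 applies.

We check the density requirement in step 2. Player $\bar R_j$ has just been refreshed. Player $R_j$ had a $24$-dense key set initially if $j=1$, and was refreshed during round $j-1$ otherwise. Since the latest such moment, there have only been moves of $\bar R_j$: at most one gate move and two refreshes. These shrink the key set of $R_j$ by a factor of at most $48\le n$. Both key sets are therefore $23$-dense in step 2. After that step they are $16$-dense and $22$-dense, and the following refreshes keep both $14$-dense. All states are thus regular.

It remains to choose the answers. We ensure that at the start of round $j$ they are explained by a path $v_1,\dots,v_j$ with $v_i\in L_i$. For $j=1$, the path consists of the root.

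Within round $j$, all moves of $\bar R_j$ precede all moves of $R_j$. The moves of $\bar R_j$ cannot query $v_j$, and we answer them along the current path. Just before answering the first move of $R_j$, or at the end of the round if there is none, we append an unqueried vertex $v_{j+1}\in L_{j+1}$. One exists because $|Q|\le\sqrt N<N$. We answer the remaining moves along the longer path. They cannot query $v_{j+1}$, which is owned by $\bar R_j$.

After the last round, an input separates the state. This contradicts Lemma 3.10. ∎

*Proof of Corollary 1.7.* The inclusion holds because majority has monotone formulas of logarithmic depth [23].

For strictness, apply Theorem 1.3 with $s=2^{\lceil\sqrt{\log\nu}\rceil}$ and $d=\lceil\log^{i+1/2}\nu\rceil$, and pad the function to $\nu$ variables. With fan-in two, its circuit has depth $O(d\log s)=O(\log^{i+1}\nu)$. Monotone threshold circuits of depth $O(\log^i\nu)$ need more than $2^{s^\varepsilon}=\nu^{\omega(1)}$ gates. ∎

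## 4 The Oracle Hierarchy

In this section and the next, put $S=2^{(\log^2n)/5}$. By (1), a circuit for $F$ with at most $s^{\varepsilon\log s}$ gates has at most $S$ nodes.

We turn such a circuit into a protocol that finds a variable equal to $1$ on $a$ and to $0$ on $b$. We then run the protocol by message moves, so that all data in the state agree with one transcript. At the end, the variable found separates the state.

#### Crossing a stratum

The *leader* of a stratum is Alice if the stratum is existential, and Bob if it is universal. The other player is the *follower*.

**Lemma 4.1.** *Let both players know a gate $g$ of an oracle circuit with at most $S$ nodes, where $g(a)=1$ and $g(b)=0$. They can find a node with the same two values outside the stratum of $g$, as follows.*

1. *The leader proposes an* exit, *using $O(\log S)$ bits.*
2. *The follower sends a one-bit* verdict. *If it is positive, the exit is the result.*
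3. *Otherwise they perform a* search *of at most $\lceil\log S\rceil$ exchanges. In each exchange, the leader sends $O(\log S)$ bits and the follower sends one bit.*

*In an alternating program, the result of a search is always an input.*

*Proof.* By duality, assume that the stratum is existential. Alice forms a sequence $g=h_0,h_1,\dots,h_t$ of nodes that are $1$ on $a$, stopping at the first node outside the stratum.

At an OR gate, she moves to a child that is $1$ on $a$. At an AND gate, she sets aside a child outside the stratum and moves to the other child. In an alternating program, she chooses the child set aside to be an input.

She announces $t$ and the exit $h_t$. The verdict is positive iff $h_t(b)=0$. Otherwise, binary search finds an $i$ with $h_i(b)=0$ and $h_{i+1}(b)=1$: Alice names nodes, and Bob reports their values. Then $h_i$ is an AND gate, and the child set aside there is $1$ on $a$ and $0$ on $b$. ∎

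This lemma also shows that our bounds are optimal for fixed $k$. For a $k$-stratified oracle circuit of size $s$, it yields a protocol with $O(k\log^2s)$ bits. By [15], there is then a monotone formula of size $s^{O(k\log s)}$. A monotone formula is a series-parallel network, so it converts to an alternating program of either type $\Sigma_1$ or $\Pi_1$ with linear overhead.

#### A quiet player triggers few queries

**Lemma 4.2.** *Consider message moves from the initial state, of total cost at most $\sqrt N$. Suppose that $P_R$ is $24$-dense at the start of some period. Suppose also that during this period $R$ makes at most $\log S+3$ moves, each with $\ell=1$ and $\delta=16$. Then these moves query at most $(\log N)/4$ vertices.*

*Proof.* Let $J$ be the set of vertices that they query, and let $t=\log S+3$. By Theorem 3.6(a) and Lemma 3.9, at least a $\frac12\,4^{-t}n^{-16|J|}$ fraction of $P_R$ survives the period. All survivors agree on $J$, so by $24$-density this fraction is at most $n^{-24|J|}$. Hence
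$$8|J|\log n\le2t+1=\tfrac25\log^2n+7.$$
For large $n$, this gives $|J|\le(\log n)/16=(\log N)/4$. ∎

#### The interval strategy

A *row* is a directed path with positions $1,\dots,N$. Suppose that the answers are explained by a path that ends at the first vertex of an entirely unqueried row.

We maintain an interval $[i,j]$ of unqueried positions, initially $[1,N]$. We always answer along the path extended through the row to position $i$. Before answering a query to a position $t\in[i,j]$, we replace the interval by the longer of $[i,t-1]$ and $[t+1,j]$. Several queries in one move are handled one at a time.

Each query to the row reduces the length of the interval plus one by at most half. After at most $(\log N)/4$ such queries, the interval still has at least $N^{3/4}-1>\sqrt N$ positions. Extending the original path to any one of these positions explains all answers.

#### The separation

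*Proof of Theorem 1.4.* The arena has vertices $(j,i,t)\in[k]\times[N]\times[N]$, where $j$ is the layer, $i$ the row, and $t$ the position. Its edges are
$$(j,i,t)\to(j,i,t+1)\quad(t<N)\qquad\text{and}\qquad(j,i,t)\to(j+1,t,1)\quad(j<k).$$
The root is $(1,1,1)$. Alice owns the odd layers and Bob the even ones.

*Upper bound.* For $w$ in layer $j$, place the gates of (2) in stratum $j$. At most one out-neighbor of $w$ lies in layer $j$. Evaluate each inner expression by starting with the term of that neighbor, if there is one, and attaching the other terms one at a time. Every restricted gate then has a child outside its stratum. This is a $\Sigma_k$ oracle circuit.

*Lower bound.* Suppose that $F$ has a $\Pi_k$ oracle circuit with at most $S$ nodes. The protocol starts at the output and has $k$ phases. In phase $j$, the players apply Lemma 4.1 if the current node lies in stratum $j$. After phase $k$, they have reached an input.

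Run the protocol by message moves, with $\delta=16$ for the follower and $\delta=24$ for the leader. End every phase $j$, even an empty one, by refreshing the leader of stratum $j$. The total cost is $O(k\log^4n)\le\sqrt N$.

Because the circuit has type $\Pi_k$, the follower in phase $j$ is the owner of layer $j$. This player's key set is $24$-dense at the start of the phase. By Lemma 4.2, at most $(\log N)/4$ vertices of layer $j$ are queried during phase $j$.

We ensure that at the start of phase $j$, the answers are explained by a path that ends at the first vertex of an unqueried row of layer $j$. This holds for $j=1$. During the phase, we use the interval strategy on that row.

If $j<k$, then at the end of the phase the interval has more than $\sqrt N\ge|Q|$ positions. It therefore contains a position $t$ for which row $t$ of layer $j+1$ is entirely unqueried. We extend the path to position $t$ and then to $(j+1,t,1)$. This restores the invariant.

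At the end, an input separates a regular state whose answers are explained by a path. This contradicts Lemma 3.10. ∎

## 5 The Alternation Hierarchy

In an alternating program, a search ends the protocol. The players therefore have only one search, and they must settle on its leader within $k$ messages. We build an arena in which they cannot learn the right leader in time.

*Proof of Theorem 1.5.* Take the layers $L_1,\dots,L_{k-1}$, with owners $R_1,\dots,R_{k-1}$, from the proof of Theorem 1.3. Give each $w\in L_{k-1}$ two private rows, called its *tails*, with an edge from $w$ to the first vertex of each. Alice owns one tail and Bob owns the other.

*Upper bound.* For $w\in L_j$ with $j\le k-2$, place the outer operation of (2) in stratum $j$ and the inner operation in stratum $j+1$. None of these gates is restricted.

Now let $w\in L_{k-1}$. Assume that Alice owns $w$; the other case is dual. The inner expressions have the form $e\wedge g_A\wedge g_B$, where $g_A$ and $g_B$ are the functions of the two tails with entry $(w,q)$.

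Every OR gate in the circuit for Bob's tail has a variable as a child. We place this circuit in the universal stratum $k$.

For each $(w,q)$, make a copy of the circuit for $g_A$. In the copy, replace every variable $e'$ belonging to the last vertex of Alice's tail by $e'\wedge g_B$. By distributivity, the copy computes $g_A\wedge g_B$, and each of its AND gates has a variable as a child. Place the copy, the conjunction with $e$, and the outer disjunction in the existential stratum $k-1$. This gives a $\Sigma_k$ alternating program.

*The protocol.* Suppose that $F$ has a $\Pi_k$ alternating program with at most $S$ nodes. Apply Lemma 4.1 repeatedly. The follower of stratum $j-1$ is the leader of stratum $j$, so the communication can be grouped into three parts.

- The *opening* consists of messages $1,\dots,k-1$. Message $j$ is sent by the leader of stratum $j$. It contains the verdict on the exit from stratum $j-1$, if one was proposed. It also proposes an exit from stratum $j$, if the current node lies there and no verdict has been negative. Messages may be empty.
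- The *deciding bit* is the verdict on the exit from stratum $k-1$, or a dummy bit if none was proposed.
- The *endgame* is a search in one stratum, or the crossing of stratum $k$, or empty.

The transcript up to the deciding bit determines the follower $W$ of the endgame. If the endgame is empty, choose $W$ arbitrarily.

Run the protocol by message moves. Use $\delta=16$ for the deciding bit and for the endgame messages of $W$, and $\delta=24$ otherwise. The total cost is $O(k\log^4n)\le\sqrt N$.

*The answers.* Start with the path consisting of the root $v_1$. Message $1$ is Bob's and cannot query $v_1$. We answer it along this path.

For $j=1,\dots,k-2$, let $I$ be the set named by the move for message $j+1$. Choose $v_{j+1}\in L_{j+1}$ such that neither it nor its tails, if it has any, meet $Q\cup I$. This is possible because $|Q\cup I|\le\sqrt N<N$. Append $v_{j+1}$ to the path and answer along the path.

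After the opening, the path $v_1,\dots,v_{k-1}$ explains the answers, and both tails of $v_{k-1}$ are unqueried.

By Theorem 3.6(a), we learn the deciding bit, and hence $W$, before we must answer the queries of that move. We extend the path into the tail owned by $W$ and use the interval strategy from then on.

Since $k\ge3$, player $W$ sent a message in the opening. After the last such message, $P_W$ was $24$-dense. From then on, $W$ sends at most $\log S+3$ one-bit messages, all with $\delta=16$. By Lemma 4.2, the chosen tail receives at most $(\log N)/4$ queries. A path therefore explains the final answers, contradicting Lemma 3.10. ∎

*Proof of Corollary 1.6.* By duality, it suffices to show that $\Sigma_k\not\subseteq\Pi_k$. Theorem 1.4 does so for oracle circuits. It also covers alternating programs with $k=1$, where the two models coincide. Theorem 1.5 covers alternating programs with $k\ge3$.

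Suppose that $\Sigma_2\subseteq\Pi_2$ for alternating programs. By duality, $\Pi_2\subseteq\Sigma_2$. In a $\Sigma_3$ program, every gate outside stratum $1$ is computed by a $\Pi_2$ program. Replacing each of these by a polynomial-size $\Sigma_2$ program would give $\Sigma_3\subseteq\Sigma_2\subseteq\Pi_3$, contradicting the case $k=3$.

Finally, $\Pi_k\subseteq\Sigma_{k+1}$ and $\Pi_k\not\subseteq\Sigma_k$ imply that $\Sigma_k\subsetneq\Sigma_{k+1}$. ∎

## 6 Conclusion

Without negations, neither logspace hierarchy collapses at any level. Likewise, removing a single layer from a monotone circuit can cost exponential size at every depth up to a fixed power of the size, even if the shallower circuit may use arbitrary monotone threshold gates. All three lower bounds follow from Theorem 3.6, which answers queries to one player's keys while leaving the other player's keys almost untouched.

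We have made no attempt to optimize $\varepsilon$. It would be interesting to know whether Theorem 1.3 extends to depth $s^{1-\eta}$ for every constant $\eta>0$. Our method also leaves open whether $\mathrm{mAC}^i\ne\mathrm{mTC}^i$ for $i\ge1$, since threshold gates save no depth on the functions of Theorem 1.3.

## References

[1] A. Bonami. Étude des coefficients de Fourier des fonctions de $L^p(G)$. *Ann. Inst. Fourier*, 1970.

[2] A. Chattopadhyay, Y. Filmus, S. Koroth, O. Meir, and T. Pitassi. Query-to-communication lifting using low-discrepancy gadgets. *SIAM J. Comput.*, 2021.

[3] X. Chen, I. C. Oliveira, and R. A. Servedio. Addition is exponentially harder than counting for shallow monotone circuits. *STOC*, 2017.

[4] S. F. de Rezende, N. Fleming, D. A. Janett, J. Nordström, and S. Pang. Truly supercritical trade-offs for resolution, cutting planes, monotone circuits, and Weisfeiler–Leman. arXiv:2411.14267.

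[5] S. F. de Rezende, J. Nordström, and M. Vinyals. How limited interaction hinders real communication (and what it means for proof and circuit complexity). *FOCS*, 2016; ECCC TR21-006.

[6] D. Gavinsky, J. Kempe, I. Kerenidis, R. Raz, and R. de Wolf. Exponential separations for one-way quantum communication complexity, with applications to cryptography. *STOC*, 2007.

[7] M. Göös, S. Lovett, R. Meka, T. Watson, and D. Zuckerman. Rectangles are nonnegative juntas. *SIAM J. Comput.*, 2016.

[8] M. Göös, G. Maystre, K. Risse, and D. Sokolov. Supercritical tradeoffs for monotone circuits. arXiv:2411.14268.

[9] M. Göös, T. Pitassi, and T. Watson. Query-to-communication lifting for BPP. *FOCS*, 2017.

[10] M. Grigni and M. Sipser. Monotone complexity. In *Boolean Function Complexity*, Cambridge University Press, 1992.

[11] A. Hajnal, W. Maass, P. Pudlák, M. Szegedy, and G. Turán. Threshold circuits of bounded depth. *J. Comput. Syst. Sci.*, 1993.

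[12] J. Håstad and M. Goldmann. On the power of small-depth threshold circuits. *Comput. Complexity*, 1991.

[13] N. Immerman. Nondeterministic space is closed under complementation. *SIAM J. Comput.*, 1988.

[14] J. Johannsen. Depth lower bounds for monotone semi-unbounded fan-in circuits. *RAIRO Theor. Inform. Appl.*, 2001.

[15] M. Karchmer and A. Wigderson. Monotone circuits for connectivity require super-logarithmic depth. *SIAM J. Discrete Math.*, 1990.

[16] M. Klawe, W. J. Paul, N. Pippenger, and M. Yannakakis. On monotone formulae with restricted depth. *STOC*, 1984.

[17] N. Nisan and A. Wigderson. Rounds in communication complexity revisited. *SIAM J. Comput.*, 1993.

[18] R. O'Donnell. *Analysis of Boolean Functions*. Cambridge University Press, 2014.

[19] R. Raz and P. McKenzie. Separation of the monotone NC hierarchy. *Combinatorica*, 1999.

[20] A. A. Razborov. Applications of matrix methods to the theory of lower bounds in computational complexity. *Combinatorica*, 1990.

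[21] W. L. Ruzzo, J. Simon, and M. Tompa. Space-bounded hierarchies and probabilistic computations. *J. Comput. Syst. Sci.*, 1984.

[22] R. Szelepcsényi. The method of forced enumeration for nondeterministic automata. *Acta Informatica*, 1988.

[23] L. G. Valiant. Short monotone formulae for the majority function. *J. Algorithms*, 1984.

[24] A. C. Yao. Circuits and local computation. *STOC*, 1989.
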